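# Energy densities determine instantons, and the generic metrics theorem for all structure groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every metric on a four-manifold outside a set of infinite codimension, the energy density of an instanton, on any open set, determines its holonomy algebra bundle with connection. We also compute the null space of Hitchin's information metric. This proves the generic nondegeneracy suggested by Groisser and Murray for $SU(2)$ over simply connected manifolds, and gives its correct form for all compact groups. The same argument extends the Freed–Uhlenbeck generic metrics theorem to instantons of full holonomy with any structure group. As a consequence, Kronheimer's coprime $PU(N)$ moduli spaces over simply connected manifolds are regular at all irreducible points for a generic metric, without holonomy perturbations.

## 1. Introduction

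Let $(M,g)$ be a connected oriented Riemannian four-manifold. Let $P\to M$ be a principal $G$-bundle with adjoint bundle $\mathfrak g_P$. All data are smooth. Structure groups have finitely many components, but are compact only when we say so. Compact groups carry a fixed invariant inner product.

An *instanton* is a connection $A$ with $F_A^-=0$; for anti-self-dual conventions, reverse the orientation. For an associated vector bundle $W$, or a parallel subbundle of one, write $H^i_A(W)$ for the cohomology of
$$\Omega^0(W)\xrightarrow{d_A}\Omega^1(W)\xrightarrow{d_A^-}\Omega^-(W).$$
Put $H^i_A=H^i_A(\mathfrak g_P)$. We call $A$ *irreducible* if $H^0_A=0$, and *regular* if $H^2_A=0$.

The *holonomy bundle* $\mathfrak h_A\subset\mathfrak g_P$ is the smallest parallel subbundle containing the values of $F_A$. By the Ambrose–Singer theorem its fibres are the Lie algebras of the holonomy groups. We call $A$ *full* if $\mathfrak h_A=\mathfrak g_P$. For $SU(2)$ over a simply connected manifold, full and irreducible mean the same thing.

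For $M$ closed and $G$ compact, the *information metric* is the pull-back of the Fisher–Rao metric under $A\mapsto|F_A|^2\,\mathrm{vol}$:
$$\mathcal I_A(a,a)=4\int_{\{F_A\ne0\}}\frac{\langle d_Aa,F_A\rangle^2}{|F_A|^2}\,\mathrm{vol},\qquad [a]\in H^1_A .$$
It is conformally invariant, but a priori only semidefinite.

### What was known

Hitchin [H] proposed $\mathcal I$ and observed that it is hyperbolic for charge one on $S^4$. Groisser and Murray [GM] treated charge-one $SU(2)$ instantons on simply connected definite manifolds. They proved that $\mathcal I$ is nondegenerate, complete and asymptotically hyperbolic in the collar, and they computed it for $\mathbb{CP}^2$. They also showed that it vanishes at reducible $SU(2)$ instantons. They suggested [GM, §2] that for generic $g$ it is nondegenerate on the whole irreducible moduli space.

Blau, Narain and Thompson [BNT] studied first-order perturbations of the charge-one example. Murray [M] proved nondegeneracy in the analogous problem for rational maps. To my knowledge the question of [GM] has remained open, as has the injectivity of the energy density map.

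Freed and Uhlenbeck proved generic regularity for $SU(2)$ and $SO(3)$; see [FU, Theorem 3.17] and [DK, §4.3]. Their argument uses that the Lie algebra has dimension three. Kronheimer [K2, §3] notes that "no such result is known for larger $N$", and he uses holonomy perturbations to construct the higher-rank Donaldson invariants. I know of no later extension to higher rank.

### Results

In §2 we define *transcendental* metrics. On a closed manifold they form a residual set in the $C^\infty$ topology. Moreover, a generic finite-dimensional family consists entirely of them.

**Theorem A (the energy density determines the instanton).** *Let $g$ be transcendental.*

1. *Let $A,A'$ be instantons with compact structure groups; $M$ need not be compact. Suppose $|F_A|=|F_{A'}|$ on a nonempty open set. Then there is a parallel isometric isomorphism of Lie algebra bundles $\mathfrak h_A\to\mathfrak h_{A'}$, over all of $M$, taking $F_A$ to $F_{A'}$.*

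   *In particular, if $M$ is simply connected, the energy density determines an $SU(2)$ instanton up to gauge. It distinguishes full $SU(N)$ instantons up to gauge and complex conjugation.*

2. *Let $M$ be closed and $G$ compact, and put $\mathfrak s_A=[\mathfrak h_A,\mathfrak h_A]$. The null space of $\mathcal I_A$ is exactly $H^1_A(\mathfrak s_A^\perp)$.*

**Theorem B (generic metrics).** *Let $M$ be closed and let $G$ be any structure group, compact or not. For a residual set of metrics, every full $G$-instanton is regular.*

From now on *generic* means transcendental and satisfying Theorem B for all groups $H\ltimes W$, where $H$ is compact and $W$ is a finite-dimensional real representation, possibly zero. There are countably many such groups, so generic metrics are residual.

Call a $PU(N)$-bundle *coprime* if it comes from a rank $N$ Hermitian bundle whose first Chern class has order $N$ in $H^2(M;\mathbb Z/N)$. On a simply connected manifold this is the condition of [K2].

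**Theorem C.** *Let $M$ be closed and simply connected, and let $g$ be generic. Every irreducible instanton is regular*

1. *on any $SU(3)$- or $PU(3)$-bundle;*
2. *on any coprime $PU(N)$-bundle, for every $N$.*

*In case 2, if $b^->0$, the entire moduli space is a smooth manifold of the expected dimension.*

**Theorem D (the information metric).** *Let $M$ be closed, $g$ generic, and $G$ compact, connected and semisimple. Let $\mathcal M$ be the moduli space of instantons on $P$.*

1. *The full instantons form an open subset $\mathcal M^{\rm full}$, which is a smooth manifold. On it $\mathcal I$ is a continuous positive definite metric, smooth near every instanton whose curvature has no zeros.*
2. *Every Cauchy sequence in $(\mathcal M^{\rm full},\mathcal I)$ has a subsequence converging in $\mathcal M$.*
3. *Suppose $M$ is simply connected and $b^->0$. Let $P$ be a nontrivial $SU(2)$-bundle, or a coprime $PU(N)$-bundle with $N$ a prime power. Then $\mathcal M^{\rm full}=\mathcal M$, and $(\mathcal M,\mathcal I)$ is complete.*

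In the $SU(2)$ setting of [GM], therefore, $\mathcal I$ is generically nondegenerate at every irreducible point and for every charge. It can be incomplete only at the reducible points.

In higher rank, fullness cannot be weakened to irreducibility in Theorem D, and genericity cannot be dropped (§8). The theorems do not decide nondegeneracy for particular metrics, such as the round $S^4$ with $G=SU(2)$ and higher charge.

### Method

In local coordinates the instanton equation is an evolution equation, in which the conformal structure enters linearly as a control. Solutions depend on functions of three variables, while the control is a function of four. Counting Taylor coefficients shows that, for a transcendental control, any identity satisfied by a solution is preserved to first order by every other control. A few explicit controls then give all the results.

This viewpoint is inspired by Sussmann's universal inputs [Su] and Sontag's universal nonsingular controls [So]. Jet counting was used to prove Petri-type conditions for linear operators by Wendl [W]; see also Doan and Walpuski [DW].

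## 2. Transcendental metrics

In oriented coordinates $(t,x^1,x^2,x^3)$, write a two-form as
$$\omega=E_i\,dt\wedge dx^i+\tfrac12\epsilon_{ijk}B^i\,dx^j\wedge dx^k .$$
The wedge pairing is $E\cdot B'+E'\cdot B$. The space $\Lambda^+$ is a maximal positive subspace and $\Lambda^-$ is its orthogonal complement. Hence
$$\Lambda^+=\{E=\mu B\},\qquad \Lambda^-=\{E=-\mu^TB\},\tag{1}$$
for a $3\times3$ matrix function $\mu$ with $\mu+\mu^T>0$. Conformal structures correspond to maximal positive subspaces [DK, §1.1], so $g\mapsto\mu$ is pointwise a submersion. We also write $\mu_\alpha$, $1\le\alpha\le9$, for the entries of $\mu$.

**Definition.** A point $p$ of a chart is *transcendental* if, after finitely many are omitted, the numbers $\partial_t^a\partial_x^\gamma\mu_\alpha(p)$ are algebraically independent over $\mathbb Q$. A chart is *good* if its transcendental points are dense. A metric is *transcendental* if $M$ is covered by good charts.

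Restrictions of good charts are good. So are the charts obtained by cyclically permuting $x^1,x^2,x^3$.

**Lemma 2.1.** *Let $M$ be closed and let $K$ be a compact manifold of dimension $d\ge0$. For a residual set of smooth families $(g_s)_{s\in K}$, every $g_s$ is transcendental.*

*Proof.* Fix a finite atlas and a countable dense set in each chart. For each chosen point $p$ and each $J$, the map $g\mapsto j_p^J\mu$ is a submersion.

Let $Y$ be an algebraic subset of this jet space, defined over $\mathbb Q$ and of codimension greater than $d$. Its real points form a closed set, which is a finite union of submanifolds of codimension greater than $d$. By transversality, the families avoiding $Y$ form an open dense set.

There are countably many triples $(p,J,Y)$. Suppose a metric avoids them all. Then, for every $J$, the transcendence degree of $j^J_p\mu$ falls short of its number of entries by at most $d$. List the derivatives by increasing order, and omit each one that is algebraic over its predecessors. At most $d$ are omitted, and the rest are algebraically independent. ∎

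Let $\Omega$ be an open subset of a good chart. Let $u:\Omega\to\mathbb R^n$ be a smooth solution of
$$\partial_tu=Q(u,\partial_xu,\mu,\partial_x\mu),\tag{2}$$
where $Q$ is a real polynomial map that is linear in $(\mu,\partial_x\mu)$.

A *differential polynomial* $\Psi[u]$ is a polynomial, with constant real coefficients, in finitely many of the derivatives $\partial_x^\gamma u$. It involves neither $t$-derivatives nor $\mu$. For any smooth matrix function $m$, define
$$\delta_mu=Q(u,\partial_xu,m,\partial_xm),\qquad \delta_m\Psi=\frac{d}{ds}\Big|_{s=0}\Psi[u+s\,\delta_mu].$$

**Lemma 2.2 (separation).**

(a) *Suppose finitely many differential polynomials $C_{\beta\alpha}$ satisfy*
$$\sum_{\beta,\alpha} C_{\beta\alpha}[u]\,\partial_x^\beta\mu_\alpha=0\quad\text{on }\Omega .\tag{3}$$
*Then every $C_{\beta\alpha}[u]$ vanishes on $\Omega$.*

(b) *If $\Psi[u]=0$ on $\Omega$, then $\delta_m\Psi=0$ on $\Omega$ for every $m$.*

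*Proof.* (a) Suppose not. Discard the terms for which $C_{\beta\alpha}[u]$ vanishes identically. Let $(\beta_0,\alpha_0)$ be the lexicographically largest remaining index. Choose a transcendental point $p$ with $c=C_{\beta_0\alpha_0}[u](p)\neq0$. Let $k$ bound all the $|\beta|$ and the orders of all the $C_{\beta\alpha}$.

For $J\ge k$, let $Y_J$ be the family of numbers
$$y_{a,\gamma,\alpha}=\partial_t^a\partial_x^\gamma\mu_\alpha(p),\qquad a+|\gamma|\le J,$$
ordered lexicographically by $(a,\gamma,\alpha)$. Let $K_J$ be the field generated by the coefficients of $Q$ and of the $C_{\beta\alpha}$, together with the components of $\partial_x^\gamma u(p)$ for $|\gamma|\le J$. Then $c\in K_J$ and $\operatorname{trdeg}_{\mathbb Q}K_J=O(J^3)$.

Differentiating (2) and using induction on $a$ gives the following fact. If $a+|\gamma|\le J$, then $\partial_t^a\partial_x^\gamma u(p)$ is a polynomial over $K_J$ in those members of $Y_J$ whose first index is less than $a$.

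Now apply $\partial_t^a\partial_x^\gamma$ to (3), where $a+|\gamma|\le J-k$, and evaluate at $p$. By the fact just stated, the derivatives of the $C_{\beta\alpha}[u]$ involve only members of $Y_J$ with first index less than $a$. The other factors in the Leibniz expansion are the $y_{a',\gamma'+\beta,\alpha}$ with $a'\le a$ and $\gamma'\le\gamma$ componentwise. The largest of these is $y_{a,\gamma+\beta_0,\alpha_0}$. It occurs exactly once, with coefficient $c$.

So $y_{a,\gamma+\beta_0,\alpha_0}$ is a polynomial over $K_J$ in earlier members of $Y_J$. This applies to $\binom{J-k+4}{4}$ distinct members. Therefore
$$\operatorname{trdeg}_{\mathbb Q}\mathbb Q(Y_J)\le|Y_J|-\binom{J-k+4}{4}+O(J^3).$$
Since $p$ is transcendental, the left side is at least $|Y_J|-O(1)$. This is a contradiction for large $J$.

(b) By linearity of $Q$, we have $\delta_m\Psi=\sum C_{\beta\alpha}[u]\,\partial_x^\beta m_\alpha$, with differential polynomials $C_{\beta\alpha}$ independent of $m$. Also $\delta_\mu\Psi=\partial_t(\Psi[u])=0$. Apply (a). ∎

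## 3. The holonomy bundle

In this section and the next, $G$ need not be compact. The first lemma holds for every metric. Its proof is the Agmon–Nirenberg argument, used for reducible connections in [DK, §4.3].

**Lemma 3.1.** *If $A$ is an instanton and $U\subset M$ is nonempty, open and connected, then $\mathfrak h_{A|U}=\mathfrak h_A|_U$.*

*Proof.* Use radial gauge on a geodesic ball $D_R(p)$, where $g=dr^2+g_r$. Fix $0<r_0<R$. Let $\mathfrak k\subset\mathfrak g$ be the holonomy algebra at $p$ of $A|_{D_{r_0}(p)}$. On $D_{r_0}(p)$ the curvature is $\mathfrak k$-valued. So is the connection form, which in radial gauge is a radial integral of the curvature.

Let $b(r)$ be the image of the connection form in $\Omega^1(S^3;\mathfrak g/\mathfrak k)$. Give $\mathfrak g/\mathfrak k$ any inner product. Self-duality reads $\partial_rA=*_r(dA+\frac12[A\wedge A])$. Since $\mathfrak k$ is a subalgebra, on compact subintervals of $(0,R)$ we have
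$$b'=Lb+\rho,\qquad L=*_rd,\qquad\|\rho\|\le C\|b\|,$$
with norms taken in $L^2(g_r)$.

Put $h=\|b\|^2$ and, where $h>0$, put $\nu=\langle Lb,b\rangle/h$. The expression $\langle Lb,b\rangle=\int\langle b\wedge db\rangle$ does not involve $g_r$, so its derivative is $2\langle b',Lb\rangle$. Also $h'=2\langle b',b\rangle+O(h)$. Since $Lb-\nu b$ is orthogonal to $b$,
$$\nu'=\frac{2\|Lb-\nu b\|^2+2\langle\rho,Lb-\nu b\rangle}{h}+O(|\nu|)\ge-C(1+|\nu|),\qquad(\log h)'\le2\nu+C.$$

Suppose $h>0$ on $(r_1,r_2]$ and $h(r_1)=0$, with $r_1\ge r_0$. The first inequality, integrated backwards from $r_2$, bounds $\nu$ above on this interval. The second then bounds $\log h$ below, a contradiction. Thus $b=0$ on $(0,R)$.

So the rank $k(p)$ of the holonomy bundle of a geodesic ball centred at $p$ does not depend on the radius. If $p'\in D_R(p)$, then $k(p')\le k(p)$. By symmetry $k$ is locally constant, hence constant. The holonomy bundles of geodesic balls therefore agree on overlaps. They glue to $\mathfrak h_A$ over $M$, and to $\mathfrak h_{A|U}$ over $U$. ∎

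On a coordinate box, choose a gauge with $A_t=0$. Write $\nabla_i$ for covariant differentiation along $\partial/\partial x^i$, and put
$$B^1=F_{23},\qquad B^2=F_{31},\qquad B^3=F_{12}.$$
By (1), the instanton equation is
$$\partial_tA_i=\mu_{ij}B^j .\tag{4}$$
This has the form (2). The corresponding variations are
$$\delta_mA_i=m_{ij}B^j,\qquad\delta_mF_{ij}=\nabla_i\delta_mA_j-\nabla_j\delta_mA_i .$$
Define $w_k=\nabla_1^kB^2$ for $k\ge0$.

**Proposition 3.2.** *On a dense subset of a good chart, the vectors $w_0,w_1,\dots$ span $\mathfrak h_A$.*

*Proof.* Start with any coordinate box. Let $r\ge0$ be the largest integer such that $w_0,\dots,w_{r-1}$ are independent at some point. Shrink to a box $\Omega$ on which they are independent everywhere, and let $V$ be the bundle they span. Then
$$\sum_{k=0}^rc_kw_k=0$$
with smooth functions $c_k$ and $c_r=1$. So $V$ is preserved by $\nabla_1$.

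Apply Lemma 2.2(b) to the components of $w_0\wedge\dots\wedge w_r=0$. The variation of this product is $w_0\wedge\dots\wedge w_{r-1}\wedge\sum c_k\delta_mw_k$. Hence, for every $m$,
$$\sum_{k=0}^rc_k\,\delta_mw_k\in V.\tag{5}$$
We take $m$ to have a single nonzero entry $f=f(x^1)$. The derivatives of $f$ at a point are arbitrary, so the coefficient of each $f^{(j)}$ in (5) lies in $V$.

*First take $m_{3l}=f$.* Then $\delta A_3=fB^l$ and $\delta A_1=0$, so $\delta w_k=-\nabla_1^{k+1}(fB^l)$. The coefficient of $f^{(r+1)}$ gives
$$B^l\in V\qquad(l=1,2,3).\tag{6}$$

*Next take $m_{1l}=f$.* Then $\delta A_1=fB^l$ and $\delta A_3=0$, so
$$\delta w_k=\nabla_1^k(f\,\nabla_3B^l)+\sum_{j<k}\nabla_1^{k-1-j}\big(f\,[B^l,w_j]\big).$$
The coefficient of $f^{(r)}$ gives
$$\nabla_3B^l\in V.\tag{7}$$
Since $\nabla_1$ preserves $V$, the terms containing $\nabla_3B^l$ can now be dropped from (5).

Let $j<r$, and suppose $[B^l,w_i]\in V$ for all $i<j$. Drop those terms too. The coefficient of $f^{(r-1-j)}$ in what remains is $[B^l,w_j]$. By induction on $j$,
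$$[B^l,V]\subset V.\tag{8}$$

*Finally, $V$ is parallel.* By (7), $\nabla_3w_0\in V$. The Bianchi identity, with (6) and (7), gives
$$\nabla_2w_0=-\nabla_1B^1-\nabla_3B^3\in V.$$
The commutators $[\nabla_3,\nabla_1]=\operatorname{ad}B^2$ and $[\nabla_1,\nabla_2]=\operatorname{ad}B^3$ preserve $V$, by (8). Induction on $k$ gives $\nabla_2w_k,\nabla_3w_k\in V$. So all three $\nabla_i$ preserve $V$.

By (4),
$$\partial_tw_0=\nabla_3(\mu_{1j}B^j)-\nabla_1(\mu_{3j}B^j)\in V,\qquad[\partial_t,\nabla_1]=\mu_{1j}\operatorname{ad}B^j .$$
The same induction shows that $\partial_t$ preserves $V$.

Thus $V$ is parallel. It contains the values of $F_A$, by (4) and (6), and it is contained in $\mathfrak h_{A|\Omega}$. By Lemma 3.1, $V=\mathfrak h_A|_\Omega$. ∎

## 4. Two vanishing results

**Proposition 4.1.** *Let $g$ be transcendental and let $A$ be an instanton.*

(a) *Let $q$ be an invariant symmetric bilinear form on $\mathfrak g$, of any signature. If $q(F_A\wedge F_A)=0$ on a nonempty open set, then $q$ vanishes identically on $\mathfrak h_A$.*

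(b) *Let $\phi\in\Omega^-(\mathfrak g_P^*)$ satisfy $d_A\phi=0$. If the contraction $\langle F_A,\phi\rangle\in\Gamma(\Lambda^+\otimes\Lambda^-)$ vanishes, then $\phi$ annihilates $\mathfrak h_A$.*

*Proof.* Work on a box in a good chart. Let $\delta=\delta_m$, where $m_{32}=1$ and all other entries are zero. Then $\delta A_3=B^2$ and $\delta A_1=\delta A_2=0$. Therefore
$$\delta w_k=-w_{k+1},\qquad\delta B^3=0.\tag{9}$$

(a) Take the box inside the given open set. The hypothesis reads $\mu_{ij}\,q(B^i,B^j)=0$. By Lemma 2.2(a), every $q(B^i,B^j)$ vanishes. In particular $q(w_0,B^3)=0$.

By (9), $\delta\,q(w_k,B^3)=-q(w_{k+1},B^3)$. Lemma 2.2(b) and induction give $q(w_k,B^3)=0$ for all $k$. By Proposition 3.2 and continuity, $B^3$ is $q$-orthogonal to $\mathfrak h_A$. Permuting the coordinates cyclically gives the same for $B^1$ and $B^2$.

So on the box, $F_A$ takes values in the $q$-orthogonal of $\mathfrak h_A$, which is a parallel subbundle. By Lemma 3.1 this subbundle contains $\mathfrak h_A$ over the box. By parallel transport it does so everywhere.

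(b) By (1), $\phi$ has $B$-components $\phi^i$ and $E$-components $-\mu_{lk}\phi^l$. The equation $d_A\phi=0$ gives
$$\partial_t\phi^i=-\epsilon^{ijk}\nabla_j(\mu_{lk}\phi^l).$$
Together with (4), this is a system of the form (2) for $u=(A_i,\phi^i)$. For our choice of $m$ we have $\delta\phi^i=-\epsilon^{ij2}\nabla_j\phi^3$. In particular $\delta\phi^2=0$, so
$$\delta\langle w_k,\phi^2\rangle=-\langle w_{k+1},\phi^2\rangle .$$
By hypothesis $\langle w_0,\phi^2\rangle=0$. Lemma 2.2(b) and Proposition 3.2 show, as before, that $\phi^2$ annihilates $\mathfrak h_A$. Cyclic permutation gives the same for $\phi^1$ and $\phi^3$. Such boxes cover $M$. ∎

## 5. Proof of Theorem A

**Part 1.** The pair $(A,A')$ is an instanton with group $G\times G'$. Its holonomy bundle $\mathfrak k\subset\mathfrak h_A\oplus\mathfrak h_{A'}$ projects onto each summand, because each image is parallel and contains the curvature.

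Apply Proposition 4.1(a) to $q=\langle\,,\rangle_{\mathfrak g}-\langle\,,\rangle_{\mathfrak g'}$. It gives $|X|=|X'|$ for all $(X,X')\in\mathfrak k$. So $\mathfrak k$ is the graph of an isometry $\theta:\mathfrak h_A\to\mathfrak h_{A'}$. Now $\mathfrak k$ is parallel, is closed under brackets, and contains the values of $(F_A,F_{A'})$. Hence $\theta$ has all the stated properties.

Suppose $M$ is simply connected and $G=G'$. Then the holonomy group of $(A,A')$ is connected. If $\theta$ at one point extends to an automorphism $\Theta$ of $G$, this group lies in the graph of $\Theta$, and so $A'\cong\Theta_*A$.

For $SU(2)$, the holonomy algebra is zero, a line, or $\mathfrak{su}(2)$. In each case $\theta$ extends to an inner automorphism. For $SU(N)$, every automorphism of the Lie algebra is inner up to complex conjugation.

**Part 2.** There is a parallel orthogonal splitting
$$\mathfrak g_P=\mathfrak s_A\oplus\mathfrak z_A\oplus\mathfrak h_A^\perp,$$
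where $\mathfrak z_A$ is the centre of $\mathfrak h_A$. Let $d_A^-a=0$. The class of $a$ is null exactly when $\langle d_Aa,F_A\rangle\equiv0$.

If $a$ takes values in $\mathfrak h_A^\perp$, it is clearly null. If it takes values in the flat bundle $\mathfrak z_A$, then Stokes' theorem gives
$$\|d_Aa\|^2=\int\langle d_Aa\wedge d_Aa\rangle=0,$$
as in [GM, §4]. So $H^1_A(\mathfrak s_A^\perp)$ is null. It remains to show that a null $a$ with values in $\mathfrak s_A$ is exact.

The group $G\ltimes\mathfrak g$ has Lie algebra $\mathfrak g\oplus\varepsilon\mathfrak g$, with $\varepsilon^2=0$. It carries the invariant form
$$q(X+\varepsilon Y,X'+\varepsilon Y')=\langle X,Y'\rangle+\langle Y,X'\rangle .$$
The connection $\hat A=A+\varepsilon a$ has curvature $F_A+\varepsilon\,d_Aa$. It is therefore an instanton, and $q(F_{\hat A}\wedge F_{\hat A})=0$.

Its holonomy bundle $\mathfrak k$ lies in $\mathfrak h_A\oplus\varepsilon\mathfrak h_A$ and projects onto $\mathfrak h_A$. By Proposition 4.1(a), $q$ vanishes on $\mathfrak k$. So if $\varepsilon Y\in\mathfrak k$, then $Y\perp\mathfrak h_A$, which forces $Y=0$.

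Thus $\mathfrak k=\{X+\varepsilon DX\}$ for an endomorphism $D$ of $\mathfrak h_A$. Since $\mathfrak k$ is closed under brackets, $D$ is a derivation. It preserves the semisimple algebra $\mathfrak s_A$. On $\mathfrak s_A$ it therefore has the form $DX=[X,v]$, for a unique smooth section $v$ of $\mathfrak s_A$.

For a section $X$ of $\mathfrak s_A$,
$$d_{\hat A}\big(X+\varepsilon[X,v]\big)=d_AX+\varepsilon[d_AX,v]+\varepsilon[X,d_Av-a].$$
As $\mathfrak k$ is parallel, the last term vanishes for all $X$. Hence $a=d_Av$. ∎

## 6. Regularity

### Proof of Theorem B

There are countably many $G$-bundles over $M$, so fix $P$. Consider the space of pairs $(g,A)$ with $g$ transcendental and $A$ a full $g$-instanton. It is second countable in the $C^\infty$ topology. By Lemma 2.1, it suffices to show that each pair $(g_0,A_0)$ has a neighbourhood whose non-regular members project to a nowhere dense set of metrics.

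Take $\Lambda^\pm$ with respect to $g_0$. For $g$ near $g_0$, the space $\Lambda_g^+$ is the graph of a map $n_g:\Lambda^+\to\Lambda^-$. Choose any Euclidean metric on $\mathfrak g_P$. Put $\mathcal S=\ker d_{A_0}^*\subset L^2_3(\Lambda^1\otimes\mathfrak g_P)$, and define
$$\Phi(g,a)=F^-_{A_0+a}-n_gF^+_{A_0+a}\in L^2_2(\Lambda^-\otimes\mathfrak g_P),\qquad a\in\mathcal S.$$
The zeros of $\Phi(g,\cdot)$ are $g$-instantons. A zero at which $D_a\Phi$ is onto is regular.

By the implicit function theorem, every connection near $A_0$ is gauge equivalent to $A_0+a$ with $a\in\mathcal S$ small. This uses only the Hodge decomposition $\operatorname{im}d_{A_0}\oplus\mathcal S$. It needs neither compactness of $G$ nor a trivial stabilizer.

At $(g_0,0)$, the operator $D_a\Phi=d_{A_0}^-|_{\mathcal S}$ is Fredholm. Its cokernel is dual, by the wedge pairing, to
$$\{\phi\in\Omega^-(\mathfrak g_P^*):d_{A_0}\phi=0\}.$$
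Varying $g$ contributes the terms $-\dot nF_{A_0}$, where $\dot n$ is an arbitrary section of $\operatorname{Hom}(\Lambda^+,\Lambda^-)$. If $\phi$ annihilates all these terms, then $\langle F_{A_0},\phi\rangle=0$ pointwise. Since $A_0$ is full, Proposition 4.1(b) gives $\phi=0$.

Hence there is a finite-dimensional space $T$ of smooth symmetric tensors such that $D\Phi$ is onto when restricted to $T\oplus\mathcal S$.

Choose a neighbourhood $\mathcal U$ of $g_0$ and $\eta>0$ so that this surjectivity and the Fredholm property persist for $g\in\mathcal U$ and $\|a\|<2\eta$. Shrinking further makes $D_a\Phi$ so close to $d_{A_0}^-$ that, in this region,
$$\|a-a'\|\le C\big(\|\Phi(g,a)-\Phi(g,a')\|+|\pi(a-a')|\big).$$
Here $\pi$ is the projection to the finite-dimensional kernel of $d_{A_0}^-|_{\mathcal S}$.

This estimate shows that the zeros with $\|a\|\le\eta$ project properly to $\mathcal U$. Let $\mathcal B\subset\mathcal U$ be the set of metrics having such a zero at which $D_a\Phi$ is not onto. By properness, $\mathcal B$ is closed in $\mathcal U$.

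For any $g\in\mathcal U$, the zeros over $(g+T)\cap\mathcal U$ with $\|a\|<2\eta$ form a smooth finite-dimensional manifold. Every point of $\mathcal B\cap(g+T)$ is a critical value of its projection to $g+T$. By Sard's theorem $\mathcal B$ has empty interior, so it is nowhere dense. ∎

### Directions normal to the holonomy algebra

Write $h^i(W)=\dim H^i_A(W)$. Applying Theorem B to noncompact groups gives an analogue of the Brill–Noether inequality.

**Proposition 6.1.** *Let $M$ be closed and $g$ generic. Let $H$ be compact, connected and semisimple, with Lie algebra $\mathfrak h$. Let $A$ be a full $H$-instanton, and let $V$ be a nontrivial absolutely irreducible real representation of $H$. Then*
$$h^1(V)\,h^2(V)\le h^1(\mathfrak h).$$

*Proof.* Let $a_1,\dots,a_r$ represent a basis of $H^1_A(V)$. Then $\hat A=A+(a_1,\dots,a_r)$ is an instanton with group $H\ltimes V^r$. We claim it is full.

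Its holonomy bundle $\mathfrak k$ projects onto $\mathfrak h_A$. So $\mathfrak k\cap V^r$ is a parallel bundle of $\mathfrak h$-submodules. Suppose it is proper. By Schur's lemma it is killed by a map $(v_i)\mapsto\sum\ell_iv_i$, with real constants $\ell_i$ not all zero. Put $a=\sum\ell_ia_i$.

The image of $\mathfrak k$ in the bundle with fibre $\mathfrak h\ltimes V$ is a bundle of subalgebras. It is parallel for $A+a$ and meets $V$ trivially. It is therefore the graph of a field of cocycles $\mathfrak h\to V$. By Whitehead's lemma, and since $V^{\mathfrak h}=0$, it equals $\{(X,Xv)\}$ for a unique smooth section $v$.

Now
$$d_{A+a}(X,Xv)=\big(d_AX,\ (d_AX)v+X(d_Av-a)\big).$$
Hence $X(d_Av-a)=0$ for all $X$, and so $a=d_Av$. This contradicts the independence of the classes $[a_i]$, and proves the claim.

Since $g$ is generic, $H^2_{\hat A}=0$. The long exact sequence of $0\to V^r\to\mathfrak h\ltimes V^r\to\mathfrak h\to0$ then shows that $H^1_A(\mathfrak h)\to H^2_A(V)^r$ is onto. ∎

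### Proof of Theorem C

Put $\chi=1+b^-\ge1$. For an orthogonal bundle $W$, the index formula [AHS] reads
$$\operatorname{ind}W:=h^1(W)-h^0(W)-h^2(W)=2p_1(W)[M]-\chi\operatorname{rk}W.\tag{10}$$
Since $h^1(V)\ge\operatorname{ind}V$, Proposition 6.1 gives
$$\operatorname{ind}V>h^1(\mathfrak h)\quad\Longrightarrow\quad H^2_A(V)=0.\tag{11}$$

Let $A$ be irreducible. Its holonomy group $H$ is connected, so $\mathfrak h$ has zero centralizer in $\mathfrak{su}(N)$. Thus $\mathfrak h$ is semisimple and acts irreducibly on $\mathbb C^N$. In particular $H$ is compact, and $A$ reduces to a full $H$-instanton. By Theorem B, $H^2_A(\mathfrak h)=0$.

**Case 1.** If $A$ is not full, then $\mathfrak h=\mathfrak{so}(3)$ and $\mathfrak{su}(3)=\mathfrak h\oplus V$, with $V=S^2_0\mathbb R^3$. The positive weights of $V$ are $1$ and $2$, so $p_1(V)=5p_1(\mathfrak h)$. By (10),
$$\operatorname{ind}V=5h^1(\mathfrak h)+10\chi.\tag{12}$$
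Now (11) gives $H^2_A(V)=0$.

**Case 2.** Write $\mathfrak h=\bigoplus\mathfrak h_i$ as a sum of simple ideals. Then $\mathbb C^N=\bigotimes\mathbb C^{n_i}$, where $\mathfrak h_i$ is the Lie algebra of a connected irreducible subgroup $\tilde H_i\subset SU(n_i)$. The centre of $\tilde H_i$ consists of scalars, so its order $z_i$ divides $n_i$.

Let $\tilde H\subset SU(N)$ be the connected subgroup with Lie algebra $\mathfrak h$. The kernel of $\tilde H\to H$ is cyclic of order $z=\operatorname{lcm}(z_i)$. The obstruction to lifting the $H$-bundle to $\tilde H$ is killed by $z$. It maps to the obstruction to lifting $P$ to $SU(N)$, which has order $N$. So $N$ divides $z$. Since $N=\prod n_i$, we conclude that
$$z_i=n_i\ \text{ for all }i,\qquad\text{and the }n_i\text{ are pairwise coprime.}\tag{13}$$

This forces $\tilde H_i=SU(n_i)$. Indeed, if $\mathfrak h_i\cong\mathfrak{su}(k)$, then $z_i\le k\le n_i$, so $k=n_i$. For all other types $z_i\le4$, so $n_i\le4$. That leaves only $Sp(2)\subset SU(4)$, whose centre has order $2$.

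Therefore $H=\prod PU(n_i)$, and
$$\mathfrak{su}(N)=\bigoplus_{S\neq\emptyset}V_S,\qquad V_S=\bigotimes_{i\in S}\mathfrak h_i .$$
The summands with $|S|=1$ make up $\mathfrak h$. Put $d_i=h^1(\mathfrak h_i)=\operatorname{ind}\mathfrak h_i$. The ratio $p_1/\operatorname{rk}$ is additive under tensor products, so (10) gives
$$\frac{\operatorname{ind}V_S}{\operatorname{rk}V_S}=\sum_{i\in S}\frac{d_i}{\dim\mathfrak h_i}+(|S|-1)\chi .$$
For $|S|\ge2$ it follows that $\operatorname{ind}V_S>\sum_{i\in S}d_i$. Apply (11) to the induced full instanton with group $\prod_{i\in S}PU(n_i)$. This gives $H^2_A(V_S)=0$. Hence $H^2_A=0$.

Finally suppose $b^->0$. A non-flat $U(1)$ instanton is full and has $h^2=b^-$, so by Theorem B there are none. A reducible instanton on $P$ would split the Hermitian bundle as $\mathcal E=\mathcal E_1\oplus\mathcal E_2$. As in [K2], this gives a $U(1)$ instanton with first Chern class
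$$Nc_1(\mathcal E_1)-\operatorname{rk}(\mathcal E_1)\,c_1(\mathcal E).$$
This class is nonzero by coprimality, a contradiction.

So all instantons on $P$ are irreducible and regular. Their holonomy groups are connected, so their stabilizers in $PU(N)$ are trivial by Schur's lemma. The moduli space is therefore a manifold of dimension $\operatorname{ind}\mathfrak g_P$. ∎

## 7. Proof of Theorem D

**Part 1.** Fullness says that finitely many parallel transports of curvature values span a fibre of $\mathfrak g_P$. This is an open condition. A full instanton has holonomy group $G$, so its stabilizer is the centre. It is regular by Theorem B. Hence $\mathcal M^{\rm full}$ is a manifold with tangent spaces $H^1_A$. Since $\mathfrak s_A=\mathfrak g_P$, Theorem A(2) shows that $\mathcal I_A$ is positive definite.

The form $F_A$ is $d_A$-harmonic and nonzero. By Aronszajn's unique continuation theorem [A], it vanishes to infinite order nowhere. Its zero set thus lies in a countable union of hypersurfaces and has measure zero.

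Off this set, the integrand defining $\mathcal I$ depends continuously on $(A,a)$. It is always bounded by $|d_Aa|^2$. Dominated convergence shows that $\mathcal I$ is continuous. Near an instanton whose curvature has no zeros, the integrand is smooth, and so is $\mathcal I$.

**Part 2.** We use the standard comparison between the Fisher and Hellinger distances. Along a smooth path $A_s$, for $\eta>0$,
$$4\,\big\|\partial_s(|F_{A_s}|^2+\eta)^{1/2}\big\|_{L^2}^2\le\mathcal I(\dot A_s,\dot A_s).$$
Take square roots, integrate in $s$, and let $\eta\to0$. This gives
$$2\,\big\||F_A|-|F_{A'}|\big\|_{L^2}\le\operatorname{dist}_{\mathcal I}([A],[A']).$$

So along a Cauchy sequence the functions $|F_{A_n}|^2$ converge in $L^1$. In particular, the energy in small balls is uniformly small. Uhlenbeck's compactness theorem ([U], [DK, §4.4]) says that such a sequence of instantons has a subsequence converging smoothly, modulo gauge, on all of $M$.

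**Part 3.** A non-full instanton on a nontrivial $SU(2)$-bundle reduces to a non-flat $U(1)$ instanton. We saw in §6 that none exist.

On a coprime $PU(N)$-bundle every instanton is irreducible. If $N$ is a prime power, (13) leaves only one factor, so every instanton is full.

In both cases $\mathcal M^{\rm full}=\mathcal M$. A continuous positive definite metric induces the manifold topology. Part 2 therefore gives completeness. ∎

## 8. The hypotheses are needed

**Fullness.** Take a generic metric on a closed simply connected manifold. An $SU(3)$ instanton with holonomy $SO(3)$ is irreducible, and it is regular by Theorem C. By Theorem A(2) and (12), the null space of $\mathcal I_A$ has dimension at least $10$. So in higher rank the suggestion of [GM] must be stated for full instantons.

**Genericity.** On the round $S^4$ there is a full $SU(3)$ instanton at which $\mathcal I$ is degenerate.

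Left-invariant connections on $\mathbb R\times SU(2)$ in temporal gauge are paths $T(t)\in\operatorname{Hom}(\mathfrak{su}(2),\mathfrak{su}(3))$. By [K1, Theorem 1] there is such an instanton whose limits as $t\to\mp\infty$ are an irreducible homomorphism $\rho$ and a nonzero reducible homomorphism. It has finite energy, so it extends to $S^4$.

By uniqueness for the instanton ODE, the subalgebra generated by the image of $T(t)$ does not depend on $t$. It contains the images of both limits. Since $\mathfrak{so}(3)$ is a maximal subalgebra, it equals $\mathfrak{su}(3)$. The holonomy bundle is a nonzero constant subspace normalized by this algebra, so the instanton is full.

Right translations preserve the energy density, which depends only on $t$. They therefore give null classes in $H^1_A$, represented on the cylinder by $T\circ\operatorname{ad}\xi$ for $\xi\in\mathfrak{su}(2)$.

Suppose all these classes vanish, so that $T\circ\operatorname{ad}\xi=-d_Av_\xi$. Each $v_\xi$ is unique, hence left-invariant. It is independent of $t$, because the left side has no $dt$ component. Thus
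$$T(t)\circ\operatorname{ad}\xi=[v_\xi,T(t)].$$
Letting $t\to-\infty$ gives $v_\xi=\rho(\xi)$. Under $\rho$, the algebra $\mathfrak{su}(3)$ is a sum of irreducibles of dimensions $3$ and $5$. By Schur's lemma, $T(t)$ is a multiple of $\rho$. Its image then fails to generate $\mathfrak{su}(3)$, a contradiction.
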